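\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ep}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\mat}[4]{\begin{psmallmatrix}#1&#2\\#3&#4\end{psmallmatrix}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
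\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Shifted convolutions beyond the exponent $1/3$]{Shifted convolutions in progressions beyond the exponent $1/3$ with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r(n)$ count the representations of $n$ as a sum of two squares. The distribution of $r(n)r(n+h)$ in arithmetic progressions governs the sieve for norms of matrices in the modular group. In that problem Friedlander and Iwaniec could treat moduli up to $x^{1/12-\ep}$, and in 2026 Sedunova reached $x^{1/6-\ep}$. For such sums the natural limit of the spectral method is $x^{1/3}$.

We prove an asymptotic formula for every square-free modulus up to $x^{1/3-\ep}$, and we pass this limit for moduli that have a divisor of suitable size. In particular, smooth square-free moduli up to $x^{1/3+\delta}$ are allowed, for an absolute $\delta>0$. The saving comes from four-point correlations of Kloosterman fractions.

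As an application, we prove Sedunova's Hypothesis $R(\theta)$ for $\theta=1/3$. It follows that $\gg x/\log x$ matrices in $\SL_2(\Z)$ have squared norm at most $x$ with at most four prime factors, where the previous bound was seven.
\end{abstract}
\maketitle

\section{Introduction: shifted convolutions in progressions}

For $n\geq0$, let $r(n)$ be the number of $\mu\in\Z[i]$ with $|\mu|^2=n$. In 1932, Estermann \cite{Est} used Kloosterman sums to prove that, for fixed $h\geq1$,
\[
\sum_{n\leq x}r(n)r(n+h)=\fS(h)x+O_{h,\ep}(x^{\frac{11}{12}+\ep}).
\]
The constant is the singular series
\begin{equation}\label{singular}
\fS(h)=\pi^2\sum_{c=1}^\infty\frac{\epsilon_c\,S(h,0;c)}{c^2},\qquad
S(a,b;c)=\sum_{u\Mod c^*}e\Big(\frac{au+b\bar u}{c}\Big),
\end{equation}
where $e(z)=e^{2\pi iz}$, and $\epsilon_c=1,0,4$ according as $c$ is odd, $c\equiv2\Mod4$, or $4\mid c$. For example, $\fS(1)=8$, $\fS(2)=4$ and $\fS(4)=10$.

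Sieve problems require the same sum over a progression,
\[
D_h(x;q,l):=\sum_{\substack{1\leq n\leq x\\ n\equiv l\Mod q}}r(n)r(n+h).
\]
When $(q,2hl(l+h))=1$, one expects that
\begin{equation}\label{expected}
D_h(x;q,l)\sim\fS(h)g(q)x,\qquad g(q):=\frac1q\prod_{p\mid q}\frac{p-\chi_4(p)}{p+\chi_4(p)},
\end{equation}
where $\chi_4$ is the non-principal character modulo $4$. The problem is to prove this for $q$ as large as possible.

For the progressions that occur in Section~2, Friedlander and Iwaniec \cite[Lemma~4.2]{FI} obtained the error term $O(x^{\frac{11}{12}+\ep})$, which allows $q\leq x^{\frac1{12}-\ep}$. Recently Sedunova \cite{Sed} refined it to
\[
O\big(q^{-\frac12}x^{\frac{11}{12}+\ep}+x^{\frac12+\ep}\big),
\]
which allows $q\leq x^{\frac16-\ep}$. The parallel problem for the divisor function has been studied by spectral methods; see Topacogullari \cite{Top} and Grimmelt and Merikoski \cite{GM}. The natural limit of these methods is an error of size $(qx)^{\frac12}$, which is as large as the main term once $q=x^{\frac13}$. We know of no asymptotic formula past that point for either problem, even under Selberg's eigenvalue conjecture.

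A single divisor function has a similar barrier at $q=x^{\frac23}$, and Irving \cite{Irv} crossed it for smooth moduli. We cross the barrier at $x^{\frac13}$ for the shifted convolution. Throughout the paper,
\[
\eta_0:=4\cdot10^{-7}.
\]

\begin{theorem}\label{thmSmooth}
Let $\delta=2\cdot10^{-11}$ and $1\leq h\leq x^{\frac12}$. Suppose that $q\leq x^{\frac13+\delta}$ is square-free, has no prime factor above $x^{\eta_0}$, and is coprime to $2hl(l+h)$. Then
\[
D_h(x;q,l)=\fS(h)g(q)x+O\Big(\frac{x^{1-\delta}}q\Big)
\]
with an absolute implied constant.
\end{theorem}

The proof uses only one divisor of $q$, and below $x^{\frac13}$ it needs none.

\begin{theorem}\label{thmMain}
Let $0<\eta\leq\eta_0$, $\delta=10^{-4}\eta$ and $1\leq h\leq x^{\frac12}$. Let $q$ be square-free and coprime to $2hl(l+h)$. Assume one of the following:
\begin{enumerate}
\item[(i)] $q\leq x^{\frac13-\eta}$;
\item[(ii)] $q\leq x^{\frac13+\delta}$, and $q$ has a divisor in $[x^\eta,x^{\eta_0}]$.
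\end{enumerate}
Then, uniformly for $0\leq X\leq x$,
\[
D_h(X;q,l)=\fS(h)g(q)X+O_\eta\Big(\frac{x^{1-\delta}}q\Big).
\]
\end{theorem}

\begin{corollary}\label{corMost}
Fix $0<\delta\leq10^{-11}$ and let $x$ be large in terms of $\delta$. For all but $O(\delta x^{\frac13+\delta})$ of the square-free $q\leq x^{\frac13+\delta}$, the conclusion of Theorem~\ref{thmMain} holds for every $1\leq h\leq x^{\frac12}$ and every $l$ with $(q,2hl(l+h))=1$. The implied constant in this count is absolute.
\end{corollary}

\begin{remark}
We have not optimized the exponents, and the gain over $\frac13$ is very small. The method gives nothing for prime $q>x^{\frac13}$, so that case of \eqref{expected} remains open.
\end{remark}

We start from the circle method with Kloosterman's parametrization of the Farey arcs by primitive vectors $v=(c,d)$. Each arc carries a Kloosterman fraction, essentially $e(h\overline{qd}/c)$, and a product of two theta values. Write $q=mk$ with $k$ small. As $v$ runs through one class modulo $m$, it meets about $k^2$ classes modulo $k$. However, each of the two theta values is then determined by a vector in a space of dimension only about $k$. A product of this kind cannot follow the oscillation of the Kloosterman fractions, provided that their four-point correlations are small. To bound the correlations, we cover the plane by lines on which all four denominators factor.

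Several of the tools are borrowed. Along each line we use the $q$-analogue of van der Corput's method, due to Heath-Brown (see \cite[Theorem~2]{HB}) and to Graham and Ringrose \cite{GR}. The covering is checked by Tur\'an's variance argument. Two-variable sums of Kloosterman fractions with arbitrary coefficients were first bounded by Duke, Friedlander and Iwaniec \cite{DFI}; see \cite{Pas2} for the current estimates. Representations of $\SL_2(\Z/q\Z)$ were combined with the trace method by Pascadi \cite{Pas1}, to treat bilinear forms in Kloosterman sums.

\section{Introduction: almost primes in the modular group}

Let $\Gamma=\SL_2(\Z)$, and for $\gamma=\mat abcd\in\Gamma$ put $\|\gamma\|^2=a^2+b^2+c^2+d^2$. There are asymptotically $6x$ matrices with $\|\gamma\|^2\leq x$. Friedlander and Iwaniec \cite{FI} showed that $\asymp x/\log x$ of them have $\|\gamma\|^2$ prime, but their lower bound assumes a hypothesis close to the Elliott--Halberstam conjecture. Unconditionally, one asks for a lower bound of the same order with few prime factors. This is a basic case of the affine sieve \cite{BGS,NS}.

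For odd $n\geq3$ we have (see \cite{FI,Sed})
\begin{equation}\label{count}
\#\{\gamma\in\Gamma:\|\gamma\|^2=n\}=\tfrac12a_n,\qquad a_n:=r(n-2)r(n+2).
\end{equation}
We put $a_n=0$ for all other $n$. For odd square-free $q$, define $E_q=E_q(x)$ by
\[
\sum_{n\leq x,\ q\mid n}a_n=8g(q)x+E_q.
\]
Sedunova \cite{Sed} proposed the following conjecture for every $\theta<1$.

\begin{definition}
Hypothesis $R(\theta)$ states that for all $\ep,A>0$,
\[
\sum_{\substack{q\leq x^{\theta-\ep}\\ q\ \mathrm{odd,\ square\text{-}free}}}|E_q|\ll_{\ep,A}\frac{x}{(\log x)^A}.
\]
\end{definition}

She proved $R(\frac16)$ and deduced the lower bound $x/\log x$ with at most seven prime factors. Case (i) of Theorem~\ref{thmMain} doubles this level.

\begin{theorem}\label{thmP4}
Hypothesis $R(\frac13)$ is true. For large $x$, there are $\gg x/\log x$ matrices $\gamma\in\Gamma$ such that $\|\gamma\|^2\leq x$ is square-free and has at most four prime factors.
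\end{theorem}

\begin{remark}
The point here is the order of magnitude. Infinitely many values with at most two prime factors already occur in the thin family $\mat1n01$, by Iwaniec's work on quadratic polynomials \cite{Iw}.
\end{remark}

A linear sieve of level $x^{\frac13}$ cannot remove the prime factors beyond $x^{\frac16}$. Case (ii) of Theorem~\ref{thmMain} applies to all the large moduli in Rosser's sieve, so we can go further.

\begin{theorem}\label{thmRough}
For large $x$, there are $\gg x/\log x$ matrices $\gamma\in\Gamma$ such that $\|\gamma\|^2\leq x$ has no prime factor below $x^{\frac16+10^{-12}}$.
\end{theorem}

Section~3 fixes the notation and describes the theta series. In Section~4 we derive Theorems~\ref{thmP4} and~\ref{thmRough} from Theorem~\ref{thmMain}. Sections~5 and~6 contain two independent estimates: a fourth moment over $\Z/q\Z$, and the correlation bound for Kloosterman fractions. We combine them in Section~7, and we prove the results of Section~1 in Section~8.

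\section{Background and notations}

The number $\ep>0$ is arbitrarily small and may change from line to line. Implied constants may depend on it. A bar over a residue denotes its inverse to the relevant modulus. Inner products are linear in the first variable.

\begin{setting}\label{setting}
The number $x$ is large, $1\leq h\leq x^{\frac12}$, and $q\leq x^{\frac25}$ is square-free and coprime to $2hl(l+h)$. We put
\[
y:=q/x,\qquad C:=\lfloor y^{-\frac12}\rfloor\gg x^{\frac3{10}}.
\]
We are given a factorization $q=mk$ with $m\leq C$ and $k\leq x^{\eta_0}$, and we put
\[
\cE:=\frac1k\Big(\frac{q^4}{C^4}+\frac{q^6}{C^6}\Big)+x^{-\eta_0}.
\]
\end{setting}

This setting is in force in the present section and in Sections~5--7.

\subsection{The theta series}
For a real matrix $\sigma=\mat abcd$ of positive determinant, write $(F|\sigma)(\tau)=(c\tau+d)^{-1}F(\sigma\tau)$. This is a right action. Let $T=\mat1101$ and $M=\mat100q$, and define
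\[
F(\tau):=\sum_{n\geq0}r(n)e(n\tau),\qquad
F_l(\tau):=\sum_{\substack{n\geq0\\ n\equiv l\Mod q}}r(n)e\Big(\frac{n\tau}q\Big).
\]
Then
\begin{equation}\label{Fl}
F_l=\sum_{j\Mod q}e(-lj/q)\,F|MT^j.
\end{equation}
We recall two classical facts. First, $F|\sigma=F$ for $\sigma\in\Gamma_1(4)$. Second, the four series $\sum_{\mu\equiv\mu_0\Mod2}e(|\mu|^2\tau/4)$ span a $\Gamma$-invariant space containing $F$. Hence for every $\sigma\in\Gamma$,
\begin{equation}\label{cusps}
(F|\sigma)(\tau)=\sum_{n\geq0}a_\sigma(n)e(n\tau/4),\qquad a_\sigma(n)\ll r(n).
\end{equation}

For $q'\mid q$, let $\cH_{q'}$ be the space of functions on $\PP^1(\Z/q'\Z)$ with counting measure, so that $\cH_{q'}=\bigotimes_{p\mid q'}\cH_p$. Let $\Omega_{q'}$ be the set of rows $(c,d)$ modulo $q'$ with $(c,d,q')=1$.

The function $F|M$ is invariant under the matrices in $\Gamma_1(4)$ whose upper right entry is divisible by $q$. So $F|M\sigma$, for $\sigma\in\Gamma$, depends only on the bottom row of $\sigma$ modulo $4$ and on the class of its top row in $\PP^1(\Z/q\Z)$. For a primitive row $v$, we can therefore define a holomorphic function $\Phi_v$ with values in $\cH_q$ by
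\[
\Phi_v(\tau)(P):=(F|M\sigma)(\tau),
\]
where $\sigma\in\Gamma$ has top row in the class $P$ and bottom row $\equiv v\Mod4$. It depends only on $v$ modulo $4$.

\begin{lemma}\label{lemNorm}
We have $\Phi_v=\Phi_v^0+\Phi_v^*$, where $\Phi_v^0$ is constant and, for $Y=\im\tau\geq1/x$,
\[
\|\Phi^0_v\|^2\ll x^\ep,\qquad\|\Phi_v^*(\tau)\|^2\ll x^\ep(Y^{-1}+Y^{-2}).
\]
\end{lemma}

\begin{proof}
Choose the matrices $\sigma$ for the different points $P$ to be congruent modulo $4$. Since $q$ is odd, we can write $M\sigma=\sigma'\mat{q_1}{4j}0{q_2}$ with $\sigma'\in\Gamma$, $q_1q_2=q$ and $0\leq j<q_2$. Different points $P$ give different pairs $(q_1,j)$, and $\sigma'$ modulo $4$ depends only on $q_1$. By \eqref{cusps},
\[
\Phi_v(\tau)(P)=\frac1{q_2}\sum_{n\geq0}a_{\sigma'}(n)\,e\Big(\frac{nq_1\tau}{4q_2}\Big)e\Big(\frac{nj}{q_2}\Big).
\]
Let $\Phi^0_v$ be the term $n=0$. Then $\|\Phi_v^0\|^2\ll\sum_{q_2\mid q}q_2^{-1}$. With $L=q_2/(q_1Y)$, orthogonality in $j$ gives
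\[
\|\Phi_v^*(\tau)\|^2\ll\sum_{q_1q_2=q}\frac1{q_2}\sum_{\substack{n,n'\geq1\\ n\equiv n'\Mod{q_2}}}r(n)r(n')e^{-\frac{\pi(n+n')}{2L}}
\ll x^\ep\sum_{q_1q_2=q}\frac L{q_2}\Big(1+\frac L{q_2}\Big).
\]
Finally, $L/q_2\leq1/Y$.
\end{proof}

For $p\mid q$ and $n\in\Z$, put $n_p:=n\,\overline{(q/p)}\in\F_p$, so that $e(n/q)=\prod_{p\mid q}e(n_p/p)$. For $\gamma\in\SL_2(\F_p)$, define a unit vector $\psi^{(p)}_{l,\gamma}\in\cH_p$ by
\[
\psi^{(p)}_{l,\gamma}\big((1:j)\gamma\big)=p^{-\frac12}e(l_pj/p)\quad(j\in\F_p),\qquad
\psi^{(p)}_{l,\gamma}\big((0:1)\gamma\big)=0.
\]
It satisfies
\begin{equation}\label{psiT}
\psi^{(p)}_{l,T^i\gamma}=e(-l_pi/p)\,\psi^{(p)}_{l,\gamma}.
\end{equation}
For $\gamma=\mat abcd\in\Gamma$, let $\psi_{l,\gamma}=\bigotimes_{p\mid q}\psi^{(p)}_{l,\gamma}$ and $v=(c,d)$. Then \eqref{Fl} gives $F_l|\gamma=\sqrt q\,\langle\Phi_v,\psi_{l,\gamma}\rangle$. For $c>0$ and $\im z>0$, this reads
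\begin{equation}\label{transform}
F_l\Big(\frac ac+z\Big)=-\frac{\sqrt q}{cz}\big\langle\Phi_v(\tau_v(z)),\psi_{l,\gamma}\big\rangle,\qquad
\tau_v(z):=-\frac dc-\frac1{c^2z}.
\end{equation}
The same formulas hold with $l+h$ in place of $l$.

\subsection{Kloosterman fractions}
Let $(c,d)=1$ and $c\neq0$. Write $q=q'q''$ with $q'=(c,q)$. Since $q$ is square-free, $q''d$ is coprime to $cq'$, and we define
\begin{equation}\label{deff}
f(c,d):=e\Big(\frac{h\,\overline{q''d}}{cq'}\Big).
\end{equation}
We put $f=0$ at all other points of $\Z^2$. For $p\mid q$ and $\gamma=\mat abcd\in\SL_2(\F_p)$, let
\[
\phi_p(\gamma):=\begin{cases}e(h_pa\bar c/p)&\text{if }c\neq0,\\ e(h_pb\bar d/p)&\text{if }c=0.\end{cases}
\]
In both cases $\phi_p(T^i\gamma)=e(h_pi/p)\phi_p(\gamma)$. For $\gamma\in\Gamma$ with $c\neq0$, we have
\[
\frac1{cq}\equiv\frac{\overline{q''}}{cq'}+\frac{\overline{cq'}}{q''}\Mod1,\qquad a\equiv\bar d(1+bc)\Mod{cq'},
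\]
and therefore
\begin{equation}\label{phase}
e\Big(\frac{ha}{cq}\Big)=f(c,d)\prod_{p\mid q}\phi_p(\gamma).
\end{equation}

For each $v\in\Omega_p$, fix $\gamma_v\in\SL_2(\F_p)$ with bottom row $v$, and set
\[
\psi_v^{(p)}:=\psi^{(p)}_{l,\gamma_v},\qquad\tilde\psi_v^{(p)}:=\phi_p(\gamma_v)\,\psi^{(p)}_{l+h,\gamma_v}.
\]
Tensor products over the primes dividing a divisor $q'$ of $q$ are denoted by $\psi_v^{(q')}$ and $\tilde\psi_v^{(q')}$. We drop the superscript when $q'=q$.

\begin{lemma}\label{lemPhase}
Let $\gamma=\mat abcd\in\Gamma$ with $c\neq0$, and let $v=(c,d)$.
\begin{enumerate}
\item For $\xi,\xi'\in\cH_q$,
\[
e\Big(\frac{ha}{cq}\Big)\langle\xi,\psi_{l,\gamma}\rangle\overline{\langle\xi',\psi_{l+h,\gamma}\rangle}
=f(v)\langle\xi,\psi_v\rangle\langle\tilde\psi_v,\xi'\rangle.
\]
\item For each $j\in\Z$ and $p\mid q$ there is a function $\omega_{p,j}$ on $\Omega_p$, of modulus $1$ and independent of $\gamma$, such that
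\[
f(c,d)=f(c+jd,d)\,e\Big(\frac{hj}{qc(c+jd)}\Big)\prod_{p\mid q}\omega_{p,j}(v)\qquad\text{if }c+jd\neq0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $p$ we have $\gamma=T^i\gamma_v$ for some $i$. The factor $e(h_pi/p)$ from $\phi_p$ cancels the two factors from \eqref{psiT}, so (1) follows from \eqref{phase}.

For (2), apply \eqref{phase} to $\gamma$ and to $\gamma'=\gamma\mat10j1$, and note that
\[
\frac ac-\frac{a+jb}{c+jd}=\frac j{c(c+jd)}.
\]
The quotient $\omega_{p,j}=\phi_p(\gamma')/\phi_p(\gamma)$ is unchanged under $\gamma\mapsto T^i\gamma$. Hence it depends only on $v$ modulo $p$.
\end{proof}

\section{Proof of Theorems~\ref{thmP4} and~\ref{thmRough}}

In this section we assume Theorem~\ref{thmMain}. Since $r(2n)=r(n)$, for odd $q$ we have
\[
\sum_{n\leq x,\ q\mid n}a_n=D_4(x-2;q,-2)-D_2\big(\tfrac{x-2}2;q,-1\big).
\]
Also $\fS(4)-\frac12\fS(2)=8$. Hence
\begin{equation}\label{Eq}
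E_q\ll_\eta x^{1-\delta}/q
\end{equation}
for all odd square-free $q$ satisfying (i) or (ii) of Theorem~\ref{thmMain}.

For odd $p$ we have $0<g(p)<1$ and $g(p)=p^{-1}+O(p^{-2})$, and $0\leq a_n\ll x^\ep$. So the sieve is linear, and the following two standard results apply. Here $0<\theta<1$ is fixed, and $q$ runs over odd square-free integers.
\begin{enumerate}
\item[(S1)] (Richert \cite{Ri}; see also \cite[Chapter~25]{Opera}.) Suppose that $\sum_{q\leq x^\theta}|E_q|\ll x^{1-\delta'}$ for some $\delta'>0$. Let $s\geq2$ be an integer with $\theta\big(s+1-\frac{\log4}{\log3}\big)>1$. Then the $n\leq x$ with at most $s$ prime factors, none below $x^{\theta/5}$, contribute $\gg x/\log x$ to $\sum a_n$.
\item[(S2)] (Rosser and Iwaniec; see \cite[Chapters~11 and~12]{Opera}.) Let $D=x^\theta$ and $z=x^\alpha$ with $0<\alpha<\theta/2$. Let $\mathcal D$ be the set of products $p_1\cdots p_s$ with $z>p_1>\dots>p_s>2$ and $p_1\cdots p_{i-1}p_i^3<D$ for every even $i\leq s$. Then the $n\leq x$ with no prime factor below $z$ contribute at least
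\[
c_0\frac x{\log x}-\sum_{q\in\mathcal D}|E_q|
\]
to $\sum a_n$, where $c_0=c_0(\alpha,\theta)>0$ and $x$ is large.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmP4}]
Summing \eqref{Eq} in case (i) gives $R(\frac13)$. Now apply (S1) with $\theta=0.3$ and $s=4$, which is allowed because $0.3\cdot3.73>1$. The $n$ divisible by the square of a prime $p\geq x^{\theta/5}$ contribute $O(x^{1-\theta/5+\ep})$. We conclude by \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRough}]
Let $\eta=10^{-7}$, $\delta=10^{-11}$ and $K=x^\eta$. We apply (S2) with $D=x^{\frac13+\delta}$ and $z=x^{\frac16+10^{-12}}$. Let $q=p_1\cdots p_s\in\mathcal D$. Since $z^2<D$, we have $p_1\cdots p_{i-1}p_i^2<D$ for every $i\leq s$, whether even or odd. In particular $q<D$.

If $q\leq D/K$, then (i) holds with $\eta/2$ in place of $\eta$. Suppose that $q>D/K$. By the inequality above, the product of the prime factors of $q$ exceeding $K^2$ is at most $D/K^2$. The remaining prime factors thus have product greater than $K$. Multiplying them one at a time, we find a divisor of $q$ in $(K,K^3]$, so (ii) holds. Therefore $\sum_{q\in\mathcal D}|E_q|\ll x^{1-\delta/2}\log x$, and the theorem follows from \eqref{count}.
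\end{proof}

\section{A fourth moment estimate}

The next estimate says that no vector can correlate strongly with many of the $\psi_v$.

\begin{proposition}\label{propFourth}
Let $q'\mid q$, let $\mathcal K$ be a finite-dimensional Hilbert space, and let $\xi\in\cH_{q'}\otimes\mathcal K$. For $v\in\Omega_{q'}$, define $\xi_v\in\mathcal K$ by $\langle\xi_v,\zeta\rangle=\langle\xi,\psi^{(q')}_v\otimes\zeta\rangle$ for all $\zeta\in\mathcal K$. Then
\[
\sum_{v\in\Omega_{q'}}\|\xi_v\|^4\ll x^\ep\|\xi\|^4.
\]
In particular, for $\xi\in\cH_{q'}$,
\begin{equation}\label{moments}
\sum_{v\in\Omega_{q'}}|\langle\xi,\psi_v^{(q')}\rangle|^4\ll x^\ep\|\xi\|^4,\qquad
\sum_{v\in\Omega_{q'}}|\langle\xi,\psi_v^{(q')}\rangle|^2\ll x^\ep q'\|\xi\|^2.
\end{equation}
The same bounds hold with $\tilde\psi$ in place of $\psi$.
\end{proposition}

We begin with a twisted second moment of Kloosterman sums.

\begin{lemma}\label{lemKl}
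Let $p$ be an odd prime. Then $\sum_{t\in\F_p^*}S(t,t;p)^2=p^2-2p-1$, and for every non-trivial character $\chi$ of $\F_p^*$,
\[
\Big|\sum_{t\in\F_p^*}\chi(t)S(t,t;p)^2\Big|\leq2p^{\frac32}.
\]
\end{lemma}

\begin{proof}
The sums $S(t,t;p)$ are real, and $u+\bar u=w+\bar w$ has $2p-4$ solutions in $(\F_p^*)^2$. So the first sum equals $p(2p-4)-(p-1)^2$.

The second sum vanishes for odd $\chi$, as $t\mapsto-t$ shows. For even $\chi$, it is a Gauss sum of modulus $\sqrt p$ times
\[
\Sigma=\sum_{u,w\in\F_p^*}\bar\chi(u+\bar u+w+\bar w).
\]
Put $s_1=uw$ and $s_2=u/w$. Then
\[
(u+\bar u+w+\bar w)^2=\frac{(1+s_1)^2}{s_1}\cdot\frac{(1+s_2)^2}{s_2},
\]
and each pair $(s_1,s_2)$ occurs $1+\big(\frac{s_1s_2}p\big)$ times. Hence
\[
\Sigma=\sum_{\lambda^2=\bar\chi}\Big(\sum_{s\in\F_p^*}\bar\lambda(s)\bar\chi(1+s)\Big)^2.
\]
There are two characters $\lambda$, and the inner sums are Jacobi sums of modulus $\sqrt p$.
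\end{proof}

\begin{lemma}\label{lemLocal}
There is an absolute constant $A$ such that, for $p\mid q$ and every operator $X$ on $\cH_p$,
\[
\sum_{v\in\Omega_p}|\langle X\psi_v^{(p)},\psi_v^{(p)}\rangle|^2\leq A\big(\|X\|_{\HS}^2+|\tr X|^2\big).
\]
\end{lemma}

\begin{proof}
We omit the superscript $(p)$. Write $X=X_0+\frac{\tr X}{p+1}I$. The scalar part contributes $O(|\tr X|^2)$, because $|\Omega_p|=p^2-1$. Let $\Pi_v$ be the orthogonal projection onto $\psi_v$. Since $\tr X_0=0$,
\[
\langle X_0\psi_v,\psi_v\rangle=\big\langle X_0,\Pi_v-\tfrac1{p+1}I\big\rangle_{\HS}.
\]
So it suffices to show that the Gram matrix
\[
G(v,v')=|\langle\psi_v,\psi_{v'}\rangle|^2-\frac1{p+1}
\]
of the operators $\Pi_v-\frac1{p+1}I$ has norm $O(1)$.

Write $\gamma_v\gamma_{v'}^{-1}=\mat ab\Delta d$. Here $\Delta=\Delta(v,v')$ is the determinant with rows $v$ and $v'$. By definition,
\[
\langle\psi_v,\psi_{v'}\rangle=\frac1p\sum_{\substack{j\in\F_p\\ a+j\Delta\neq0}}e\Big(\frac{l_p}p\big(j-(b+jd)\overline{(a+j\Delta)}\big)\Big).
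\]
If $\Delta=0$, this has modulus $1$ for $v'=\pm v$ and vanishes otherwise. If $\Delta\neq0$, the substitution $u=a+j\Delta$ shows that its modulus is $|S(l_p\bar\Delta,l_p\bar\Delta;p)|/p$. Expanding in multiplicative characters, all extended by $\chi(0)=0$, we obtain
\[
G(v,v')=\mathbf 1_{v'=\pm v}+\Big(b_{\chi_0}\mathbf 1_{\Delta\neq0}-\frac1{p+1}\Big)+\sum_{\chi\neq\chi_0}b_\chi\,\chi(\Delta).
\]
By Lemma~\ref{lemKl}, $b_{\chi_0}=p^{-1}+O(p^{-2})$ and $b_\chi\ll p^{-\frac32}$ for $\chi\neq\chi_0$.

The first two terms are symmetric matrices with bounded absolute row sums, so they have norm $O(1)$. Let $K_\chi$ be the matrix $\chi(\Delta(v,v'))$. For $t\neq0$, the matrix $e(t\Delta(v,v')/p)$ on $\F_p^2$ is $p$ times a unitary matrix. Expanding $\chi$ by a Gauss sum therefore gives $\|K_\chi\|\leq p^{\frac32}$. Moreover $K_\chi(tv,t'v')=\chi(tt')K_\chi(v,v')$, so $K_\chi^*K_{\chi'}=K_\chi K_{\chi'}^*=0$ for $\chi\neq\chi'$. The last term thus has norm $\max_{\chi\neq\chi_0}|b_\chi|\,\|K_\chi\|\ll1$.
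\end{proof}

\begin{proof}[Proof of Proposition~\ref{propFourth}]
Lemma~\ref{lemLocal} is an inequality between positive semidefinite Hermitian forms, and such inequalities can be tensored. For an operator $X$ on $\cH_{q'}$ we get
\[
\sum_{v\in\Omega_{q'}}|\langle X\psi_v^{(q')},\psi_v^{(q')}\rangle|^2\leq A^{\omega(q')}\sum_{n\mid q'}\|\tr_nX\|_{\HS}^2,
\]
where $\omega(q')$ is the number of prime factors of $q'$ and $\tr_n$ is the partial trace over $\cH_n$.

Take $X$ to be the partial trace over $\mathcal K$ of the operator $\langle\,\cdot\,,\xi\rangle\xi$. Then $\langle X\psi_v^{(q')},\psi_v^{(q')}\rangle=\|\xi_v\|^2$. Each $\tr_nX$ is positive semidefinite with trace $\|\xi\|^2$, so its Hilbert--Schmidt norm is at most $\|\xi\|^2$. This proves the main bound. The case $\mathcal K=\C$ and the Cauchy--Schwarz inequality give \eqref{moments}. We used only $(l,q)=1$, so the argument also applies to $l+h$.
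\end{proof}

\section{Correlations of Kloosterman fractions}

\begin{definition}
A function $W:\R^2\to\C$ is a \emph{regular weight} if it is supported in $[-C,C]^2$, and both its supremum and its total variation along any straight line are $O(1)$.
\end{definition}

\begin{proposition}\label{propCorr}
Let $u_1,\dots,u_4\in m\Z^2\cap[-2C,2C]^2$, and suppose that one of them differs from the other three. Let $W$ be a regular weight, and let $\varpi:\Z^2\to\C$ be periodic modulo $4k$ with $|\varpi|\leq1$. Then
\[
\sum_{v\in\Z^2}W(v)\varpi(v)\,\overline{f(v+u_1)}f(v+u_2)\overline{f(v+u_3)}f(v+u_4)\ll C^2x^{-5\eta_0}.
\]
\end{proposition}

We need a simple form of the $q$-van der Corput method, and we include its proof.

\begin{lemma}\label{lemVdC}
Let $p$ be a prime and $p\nmid A$. Put $K(d)=e(A\bar d/p)$ if $p\nmid d$, and $K(d)=0$ otherwise. For $1\leq i\leq s$, let $b_i:\Z\to\C$ have period $N_i$, where $p\nmid N_i$ and $|b_i|\leq1$. Then for every interval $J$ of integers,
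\[
\sum_{d\in J}K(d)b_1(d)\cdots b_s(d)\ll_s|J|\,p^{-2^{-s-1}}+p(N_1+\dots+N_s).
\]
\end{lemma}

\begin{proof}
Replace $d$ by $d+t_1N_1+\dots+t_sN_s$ and average over $0\leq t_i<p$. This changes the sum by $O(p\sum N_i)$. Now fix $d$. The factor $b_i$ does not depend on $t_i$, so one application of the Cauchy--Schwarz inequality for each $i$ removes all the $b_i$. Since $t_iN_i$ is uniformly distributed modulo $p$, the $2^s$-th power of the modulus of the average is at most
\[
\frac1{p^{s+1}}\sum_{z_1,\dots,z_s\in\F_p}\ \sum_{z\in\F_p}\ \prod_{I\subseteq\{1,\dots,s\}}K_I\Big(z+\sum_{i\in I}z_i\Big),
\]
where $K_I$ is $K$ or $\overline K$ according to the parity of $|I|$.

For all but $O_s(p^{s-1})$ tuples $(z_i)$, the $2^s$ subset sums are distinct. The sum over $z$ is then an additive character sum of a non-constant rational function with $2^s$ simple poles. By Weil's bound for such sums \cite{Weil,MM}, it is $O_s(\sqrt p)$. So the display is $O_s(p^{-\frac12})$.
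\end{proof}

\begin{proof}[Proof of Proposition~\ref{propCorr}]
Let $w_1,\dots,w_s$ be the distinct vectors among the $u_i$, where $s\leq4$ and $w_1$ occurs exactly once. Put $U=\lfloor x^{1/400}\rfloor$, so that $U^{51}\leq C$. Let $\mathcal Q=\Z^2\cap[-C,C]^2$. For $1\leq j\leq U$, define
\[
L_j(c,d):=c+jd,\qquad n_i=n_i(v,j):=L_j(v+w_i)\quad(1\leq i\leq s),\qquad n_0:=n_1.
\]
On $\mathcal Q$ we have $|n_i|\leq6jC$.

\emph{Step 1: covering by lines.} Let $\cP_0$ be the set of primes in $(U,2U]$ not dividing $hq$. For $1\leq i\leq s$, let $\cP_i$ be the set of primes in $(2^iU^6,2^{i+1}U^6]$ not dividing $q$. These sets are disjoint. Put
\[
\lambda_j(v):=\prod_{i=0}^s\Big(\frac1{|\cP_i|}\sum_{p\in\cP_i}p\,\mathbf 1_{p\mid n_i}\Big).
\]
This weight is constant on each line $L_j=\mathrm{const}$. If no $n_i$ vanishes, then $\lambda_j(v)\ll(\log x)^5$. At the remaining $O(C)$ points of $\mathcal Q$ we have $\lambda_j(v)\ll U^{25}$.

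Let $j\neq j'$ and $p,p'\in\cP_i$. The two conditions $p\mid L_j(v+w)$ and $p'\mid L_{j'}(v+w)$ have joint density $1/(pp')$ for any $w$. This is also true when $p=p'$, since then $p\nmid j-j'$. So $\lambda_j\lambda_{j'}$ is an average of non-negative functions with mean $1$ and period $O(U^{50})$. Its mean over $\mathcal Q$ is therefore $1+O(U^{50}/C)$, and the same holds for $\lambda_j$. The terms $j=j'$ are covered by the pointwise bounds. Hence
\[
\sum_{v\in\mathcal Q}\Big|\frac1U\sum_{j=1}^U\lambda_j(v)-1\Big|^2\ll x^\ep\frac{C^2}U.
\]
By the Cauchy--Schwarz inequality, we may insert the factor $U^{-1}\sum_j\lambda_j(v)$ into our sum with an error $O(x^\ep C^2U^{-\frac12})$.

\emph{Step 2: discarding bad lines.} We first discard the at most three values of $j$ for which $L_j(w_1-w_i)=0$ for some $i\geq2$. Fix one of the other values. There are $O(jC)$ lines $L_j=\mathrm{const}$ that meet $\mathcal Q$, and each contains $O(C/j)$ of its points. Call such a line \emph{good} if
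\begin{enumerate}
\item[(a)] $|n_i|\geq C/U$ and $(n_i,q)\leq U$ for every $i$;
\item[(b)] no $n_i$ is divisible by the square of a prime exceeding $U$;
\item[(c)] no prime in $\cP_0$ divides both $n_1$ and some $n_i$ with $i\geq2$.
\end{enumerate}
Any one of the $n_i$ determines the line. Also $n_1-n_i=L_j(w_1-w_i)$ is a fixed non-zero integer, so it has $O(1)$ prime factors in $\cP_0$. Thus $O(x^\ep jC/U)$ lines are not good. All the terms discarded in this step contribute $O(x^\ep C^2/U)$.

\emph{Step 3: the sum along a good line.} We apply Lemma~\ref{lemPhase}(2) at each point $v+u_i$. Let $c_i$ be its first coordinate. Since $h\leq x^{\frac12}\ll qC$, the exponential factor in that lemma is $1+O(U^2/|c_i|)$ on good lines. Replacing it by $1$, and allowing for the points with $c_i=0$, costs $O(x^\ep U^2C)$ in total.

The four points $v+u_i$ are congruent modulo $m$, and two of the four factors are conjugated. Hence the factors $\omega_{p,j}$ with $p\mid m$ cancel. We absorb those with $p\mid k$ into $\varpi$.

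Take a good line on which $\lambda_j\neq0$, and parametrize it by the second coordinate $d$ of $v+w_1$. Apart from $W$, the summand is now a function of period $4k$ times a product of functions $f(n_i,d+d_i)$ and their conjugates. Here $d_1=0$, and the index $i=1$ occurs exactly once. Choose $p_i\in\cP_i$ dividing $n_i$, for $0\leq i\leq s$. By (b), \eqref{deff} and the Chinese remainder theorem, for $i\geq2$ the function $f(n_i,\cdot)$ is a product of two functions bounded by $1$, with periods
\[
p_i\ll U^6\qquad\text{and}\qquad\frac{|n_i|\,(n_i,q)}{p_i}\ll\frac C{U^4}.
\]
For $i=1$ we also split off the component modulo $p_0$. As $p_0\nmid hq$, this component is a function $K$ as in Lemma~\ref{lemVdC}. By (b) and (c), all the other periods are coprime to $p_0$.

There are at most nine such periodic factors. Lemma~\ref{lemVdC} and partial summation bound the sum along the line by
\[
\ll\frac Cj\,U^{-1/1024}+\frac C{U^3}\ll\frac Cj\,U^{-1/1024}.
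\]
Summing over the lines with the weights $\lambda_j$ and averaging over $j$ gives $O(x^\ep C^2U^{-1/1024})$. This suffices, because $1/409600>5\eta_0$.
\end{proof}

\section{Estimating a bilinear form}

\begin{proposition}\label{propBil}
Let $W$ be a regular weight and $v_0\in\Z^2$. For all $\xi,\xi'\in\cH_q$,
\[
\sum_{v\equiv v_0\Mod4}W(v)f(v)\langle\xi,\psi_v\rangle\langle\tilde\psi_v,\xi'\rangle
\ll x^\ep\,\frac{C^2}q\,\cE^{\frac14}\,\|\xi\|\,\|\xi'\|,
\]
where $v$ runs over primitive vectors.
\end{proposition}

\begin{proof}
Put $\alpha(v)=W(v)f(v)\mathbf 1_{v\equiv v_0\Mod4}$, and write $\cH_q=\cH_m\otimes\cH_k$. For $\nu\in\Omega_m$, let $\xi_\nu$ and $\xi'_\nu$ be the vectors in $\cH_k$ obtained as in Proposition~\ref{propFourth}, from $\psi_\nu^{(m)}$ and $\tilde\psi_\nu^{(m)}$ respectively. Define an operator on $\cH_k$ by
\[
A_\nu:=\sum_{v\equiv\nu\Mod m}\alpha(v)\,\langle\,\cdot\,,\psi_v^{(k)}\rangle\,\tilde\psi_v^{(k)}.
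\]
Our sum is $\Sigma=\sum_\nu\langle A_\nu\xi_\nu,\xi'_\nu\rangle$. We have $|\Omega_m|\leq m^2$ and $\|A_\nu\|^4\leq\tr(A_\nu^*A_\nu)^2$. So H\"older's inequality and Proposition~\ref{propFourth} give
\begin{equation}\label{holder}
|\Sigma|^4\ll x^\ep m^2\|\xi\|^4\|\xi'\|^4\sum_{\nu\in\Omega_m}\tr(A_\nu^*A_\nu)^2.
\end{equation}
The last sum equals
\begin{multline*}
\sum_{v_1\equiv v_2\equiv v_3\equiv v_4\Mod m}\overline{\alpha(v_1)}\alpha(v_2)\overline{\alpha(v_3)}\alpha(v_4)\\
\times\langle\tilde\psi^{(k)}_{v_2},\tilde\psi^{(k)}_{v_1}\rangle
\langle\psi^{(k)}_{v_3},\psi^{(k)}_{v_2}\rangle
\langle\tilde\psi^{(k)}_{v_4},\tilde\psi^{(k)}_{v_3}\rangle
\langle\psi^{(k)}_{v_1},\psi^{(k)}_{v_4}\rangle.
\end{multline*}

Suppose first that no $v_i$ differs from all the other three. Then the four vectors form two equal pairs $v,v$ and $v',v'$, possibly with $v=v'$. For each of the three pairings, the term is
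\[
\ll|\langle\psi_v^{(k)},\psi_{v'}^{(k)}\rangle|^2+|\langle\tilde\psi_v^{(k)},\tilde\psi_{v'}^{(k)}\rangle|^2.
\]
For fixed $v$, the vectors $v'\equiv v\Mod m$ in $[-C,C]^2$ meet each class modulo $k$ at most $O(1+C^2/q^2)$ times. By the second bound in \eqref{moments}, these terms contribute $O\big(x^\ep C^2k(1+C^2/q^2)\big)$.

In the remaining terms we write $v_i=v+u_i$ with $u_1=0$. Since $m\leq C$, there are $O(C^6/m^6)$ choices of $(u_2,u_3,u_4)$. For each choice, the four values of $W$ multiply to a regular weight in $v$. The inner products and the conditions modulo $4$ form a function of period $4k$ that is bounded by $1$. By Proposition~\ref{propCorr}, these terms contribute $O(C^8m^{-6}x^{-5\eta_0})$.

We insert both bounds in \eqref{holder} and use $m=q/k$:
\[
|\Sigma|^4\ll x^\ep\,\frac{C^8}{q^4}\Big(\frac{q^6}{kC^6}+\frac{q^4}{kC^4}+k^4x^{-5\eta_0}\Big)\|\xi\|^4\|\xi'\|^4.
\]
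As $k\leq x^{\eta_0}$, the bracket is at most $\cE$.
\end{proof}

\section{Proof of theorems on shifted convolutions}

\subsection{Proof of Theorems~\ref{thmSmooth} and~\ref{thmMain} and Corollary~\ref{corMost}}
For $t\in\R$, define
\[
I(t):=\sum_{\substack{n\geq0\\ n\equiv l\Mod q}}r(n)r(n+h)\,e(nt/x)\,e^{-4\pi n/x}.
\]

\begin{proposition}\label{propMain}
In Setting~\ref{setting}, let $1\leq B\leq Z\leq C^{\frac12}$ and $|t|\leq B$. Then
\begin{multline*}
I(t)=\fS(h)g(q)\int_0^\infty e(ut/x)\,e^{-4\pi u/x}\,du\\
+O\Big(\frac{x^{1+\ep}}q\Big(B^6Z^{-\frac14}\Big(1+\frac qC\Big)+Z^{15}\cE^{\frac14}\Big)\Big).
\end{multline*}
\end{proposition}

We first deduce the results of Section~1 from this proposition.

\begin{proof}[Proof of Theorem~\ref{thmMain}]
We may assume that $x$ is large in terms of $\eta$. Take $k=1$ in case (i), and let $k$ be the given divisor in case (ii). Since $q/C\asymp(q^3/x)^{\frac12}$, in both cases we have $m=q/k\leq C$ and
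\[
1+q/C\ll x^{\frac32\delta},\qquad\cE\ll x^{9\delta-\eta}.
\]
Put $B_0=x^{2\delta}$, $B=B_0^2$ and $Z=x^{120\delta}$.

Choose a smooth $V:\R\to[0,1]$ that equals $1$ on $[0,X/x]$, is supported in $[-1,X/x+1/B_0]$, and has $\int|V''|\ll B_0$. Then
\[
V(u)e^{4\pi u}=\int_\R\tilde V(t)e(ut)\,dt,\qquad\tilde V(t)\ll\min(1,B_0t^{-2}).
\]
The bound $r(n)\ll(n+1)^\ep$ gives
\[
D_h(X;q,l)=\int_\R\tilde V(t)I(t)\,dt+O\Big(\frac{x^{1+\ep}}{qB_0}\Big).
\]
For $|t|\leq B$ we use Proposition~\ref{propMain}. For $|t|>B$ we note that $I(t)$ and its main term are both $O(x^{1+\ep}/q)$. The main terms integrate to
\[
\fS(h)g(q)\int_0^\infty V(u/x)\,du=\fS(h)g(q)\big(X+O(x/B_0)\big).
\]
So the total error is $O(x^{1+\ep}/q)$ times
\begin{multline*}
B_0^{-1}+B_0^{13}Z^{-\frac14}x^{\frac32\delta}+B_0Z^{15}x^{(9\delta-\eta)/4}\\
\leq x^{-2\delta}+x^{-\frac52\delta}+x^{1805\delta-2500\delta}\ll x^{-2\delta}.
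\end{multline*}
Taking $\ep=\delta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSmooth}]
Apply Theorem~\ref{thmMain} with $\eta=\eta_0/2$, and suppose that (i) fails. If $q$ has a prime factor in $[x^\eta,x^{2\eta}]$, then (ii) holds. Otherwise all prime factors of $q$ are below $x^\eta$, and some product of them lies in that interval.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corMost}]
Take $\eta=10^4\delta$. By the upper bound sieve and Mertens' theorem, the proportion of $q\leq x^{\frac13+\delta}$ with no prime factor in $[x^\eta,x^{\eta_0}]$ is $O(\eta/\eta_0)$. All other square-free $q$ in this range satisfy (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{propMain}}
By orthogonality,
\begin{equation}\label{circle}
e^{-2\pi h/x}I(t)=\int_{\R/\Z}F_l(u+ty+iy)\,\overline{F_{l+h}(u+iy)}\,e(hu/q)\,du.
\end{equation}
The integrand has period $1$. We use the Farey dissection of order $C$, cutting each arc at its own fraction. The resulting half-arcs are indexed by the primitive $v=(c,d)$ with $1\leq c\leq C$ and $C-c<|d|\leq C$. They are given by
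\begin{equation}\label{arcs}
u=\frac ac+\beta,\qquad ad\equiv1\Mod c,\qquad\beta d<0,\qquad|\beta|\leq\frac1{c(c+|d|)}.
\end{equation}
The full arc at $a/c$ contains $|\beta|\leq1/(2cC)$ and is contained in $|\beta|\leq1/(c(C+1))$.

Put $z=\beta+iy$ and $z_1=z+ty$. On the arcs we have $c^2|z|^2\leq2y$, and $|z_1|/|z|$ lies between $1/(2B)$ and $2B$. Since $\im\tau_v(z)=y/(c^2|z|^2)$, it follows that
\begin{equation}\label{heights}
\im\tau_v(z)\geq\frac12,\qquad\im\tau_v(z_1)\geq\frac1{8B^2}.
\end{equation}
We call an arc \emph{major} if $c\leq C/Z$, and \emph{minor} otherwise. Recall that $C^2\asymp1/y=x/q$.

\subsubsection*{The minor arcs}
Here $|\beta|\leq2Zy$. For fixed $\beta$, let $\mathcal R_\beta\subset\R^2$ be the region
\[
C/Z<c\leq C,\qquad C-c<|d|\leq C,\qquad\beta d<0,\qquad c(c+|d|)|\beta|\leq1.
\]
By \eqref{transform} and Lemma~\ref{lemPhase}(1), the minor arcs contribute
\[
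\int_{|\beta|\leq2Zy}\frac{q\,e(h\beta/q)}{z_1\bar z}\sum_{v\in\mathcal R_\beta}\frac{f(v)}{c^2}
\big\langle\Phi_v(\tau_v(z_1)),\psi_v\big\rangle\big\langle\tilde\psi_v,\Phi_v(\tau_v(z))\big\rangle\,d\beta.
\]
We split the sum into classes $v_0$ modulo $4$, on which $\Phi_v=\Phi_{v_0}$.

Let $R=8Z^2$. Both $\tau_v(z)$ and $\tau_v(z_1)$ have modulus at most $R$ and imaginary part at least $1/R$. We remove the dependence of $\Phi_{v_0}$ on $v$ by Cauchy's formula
\[
\Phi_{v_0}(\tau)=\frac1{2\pi i}\oint\frac{\Phi_{v_0}(s)}{s-\tau}\,ds,
\]
taken over the boundary of the rectangle $|\re s|\leq2R$, $1/(2R)\leq\im s\leq2R$. This contour has length $O(R)$. On it, $\|\Phi_{v_0}(s)\|\ll x^\ep R$ by Lemma~\ref{lemNorm}. For $s_1,s_2$ on the contour, set
\[
W(v):=\frac{C^2}{R^3c^2}\cdot\frac{\mathbf 1_{\mathcal R_\beta}(v)}{(s_1-\tau_v(z_1))\,\overline{(s_2-\tau_v(z))}}.
\]
Then $W\ll1$. A straight line meets $\mathcal R_\beta$ in $O(1)$ intervals. On each of them the real and imaginary parts of $W$ are rational functions of bounded degree, so they have $O(1)$ monotone pieces. Hence $W$ is a regular weight.

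We now apply Proposition~\ref{propBil} with $\xi=\Phi_{v_0}(s_1)$ and $\xi'=\Phi_{v_0}(s_2)$, and use $|z_1z|\geq y^2$. The minor arcs contribute
\begin{equation}\label{minor}
\ll x^\ep\cdot Zy\cdot\frac q{y^2}\cdot\frac{R^3}{C^2}\cdot R^4\cdot\frac{C^2}q\,\cE^{\frac14}\ll x^\ep C^2Z^{15}\cE^{\frac14}.
\end{equation}

\subsubsection*{The constant terms on the major arcs}
Near $a/c$, write $F_l=F_l^0+F_l^*$, where the two parts are obtained by inserting $\Phi_v^0$ and $\Phi_v^*$ in \eqref{transform}. The product $zF_l^0(a/c+z)$ is constant. It equals the limit of $zF_l(a/c+z)$ as $z\to0$ along the imaginary axis. Summing over $\mu\in\Z[i]$ in classes modulo $cq$, we find
\[
F_l^0\Big(\frac ac+z\Big)=\frac{iq}{2z}\cdot\frac1{(cq)^2}\sum_{\substack{\mu\Mod{cq}\\ |\mu|^2\equiv l\Mod q}}e\Big(\frac{a|\mu|^2}{cq}\Big).
\]
In particular the splitting depends only on $a/c$, and not on the choice of $d$.

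Suppose that a prime $p$ divides $(c,q)$. Every $\mu$ in the sum is non-zero modulo $p$, so averaging over $\mu\mapsto\mu+(cq/p)\mu'$ shows that the sum vanishes. For $(c,q)=1$, the Chinese remainder theorem gives
\[
F_l^0\Big(\frac ac+z\Big)=\frac{i\rho(q)}{2q}\,\frac{\mathcal G(a\bar q;c)^2}{c^2z}\,e\Big(\frac{al\bar c}q\Big),\qquad
\rho(q):=\prod_{p\mid q}(p-\chi_4(p)).
\]
Here $\mathcal G(a;c)=\sum_{u\Mod c}e(au^2/c)$, and $|\mathcal G(a;c)|^4=\epsilon_cc^2$ when $(a,c)=1$. Thus $F_l^0(a/c+z)\ll x^\ep/(c|z|)$, and
\begin{equation}\label{F0}
\sum_{c\leq C}\ \sum_{a\Mod c^*}\int_\R\Big|F_l^0\Big(\frac ac+z\Big)\Big|^2d\beta\ll x^\ep C^2.
\end{equation}

Consider the contribution of $F_l^0\,\overline{F_{l+h}^0}$ to the major arcs in \eqref{circle}. Extending each arc to $\beta\in\R$ costs $O(x^\ep BC^2/Z)$. We have $e(\frac{ha}{cq}-\frac{ha\bar c}q)=e(\frac{ha\bar q}c)$, and by the residue theorem
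\[
\int_\R\frac{e(h\beta/q)}{(\beta+ty+iy)(\beta-iy)}\,d\beta=\frac{2\pi i\,e^{-2\pi h/x}}{(t+2i)y}.
\]
So the extended arcs give
\[
e^{-2\pi h/x}\cdot\frac{ix}{2\pi(t+2i)}\cdot\frac{\pi^2\rho(q)^2}{q^3}\sum_{\substack{c\leq C/Z\\ (c,q)=1}}\frac{\epsilon_c\,S(h,0;c)}{c^2}.
\]
The second factor equals $\int_0^\infty e(ut/x)e^{-4\pi u/x}du$. Since $|S(h,0;c)|\leq(h,c)$, completing the sum over $c$ costs $O(x^\ep CZ)$, and $CZ\leq C^2/Z$. The Euler factor of \eqref{singular} at $p\mid q$ is $1-p^{-2}$, and
\[
\frac{\rho(q)^2}{q^3}\prod_{p\mid q}(1-p^{-2})^{-1}=g(q).
\]
Therefore the constant terms contribute
\begin{equation}\label{main}
e^{-2\pi h/x}\,\fS(h)g(q)\int_0^\infty e(ut/x)\,e^{-4\pi u/x}\,du+O(x^\ep BC^2/Z).
\end{equation}

\subsubsection*{The remaining terms on the major arcs}
We claim that
\begin{equation}\label{Fstar}
\sum_{c\leq C/Z}\ \sum_{a\Mod c^*}\ \int_{c^2|z|^2\leq8B^2y}\Big|F_l^*\Big(\frac ac+z\Big)\Big|^2d\beta\ll x^\ep B^6Z^{-\frac12}C(C+q).
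\end{equation}
For each $(a,c,\beta)$, choose $d\equiv\bar a\Mod c$ so that $\tau=\tau_v(z)$ has $|\re\tau|\leq\frac12$. The point $\tau$ lies on the circle
\[
\mathcal C_v:=\{\tau:\ \im\tau=y|c\tau+d|^2\},
\]
which is tangent to the real axis, and $|d\tau|=d\beta/(c^2|z|^2)$. For $H>0$, let $\mathcal B_H$ be the rectangle $|\re\tau|\leq\frac12$, $H\leq\im\tau\leq2H$. By \eqref{transform}, the left side of \eqref{Fstar} is at most the sum of
\[
\Sigma_H:=q\sum_{\substack{v=(c,d)\ \mathrm{primitive}\\ 1\leq c\leq C/Z}}\ \int_{\mathcal C_v\cap\mathcal B_H}|\langle\Phi_v^*(\tau),\psi_v\rangle|^2\,|d\tau|
\]
over $O(\log x)$ dyadic values $H\in[1/(8B^2),1/y]$. We make three observations.

First, $\mathcal C_v\cap\mathcal B_H$ has length $O(1+\sqrt H)$. Indeed, if the radius of $\mathcal C_v$ is at most $4H$, a vertical strip of width $1$ cuts off arcs of this length. If the radius is larger, the circle has bounded slope below height $2H$.

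Second, let $\mathcal B_H'$ be the $H/2$-neighbourhood of $\mathcal B_H$, which has area $O(H(1+H))$. For holomorphic $\varphi$, the mean value inequality gives
\[
\sup_{\mathcal B_H}|\varphi|^2\ll H^{-2}\iint_{\mathcal B'_H}|\varphi|^2.
\]

Third, $\mathcal C_v$ meets $\mathcal B_H$ only if $|d|\ll N_2:=C(1+\sqrt H)$. Put $N_1:=C/Z$, and let $\mu(\nu)$ be the number of such $v$ in the class $\nu\in\Omega_q$. Then
\[
q^2\sum_\nu\mu(\nu)^2\ll N_1N_2(q+N_1)(q+N_2)\ll Z^{-1}C^2(C+q)^2(1+\sqrt H)^2.
\]
By the Cauchy--Schwarz inequality and the first bound in \eqref{moments}, the sum over these $v$ satisfies
\[
q\sum_v|\langle\xi,\psi_v\rangle|^2\ll x^\ep Z^{-\frac12}C(C+q)(1+\sqrt H)\|\xi\|^2\qquad(\xi\in\cH_q).
\]

We split $v$ into classes $v_0$ modulo $4$ and apply this with $\xi=\Phi^*_{v_0}(s)$ for $s\in\mathcal B'_H$. With Lemma~\ref{lemNorm}, the three observations give
\begin{align*}
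\Sigma_H&\ll x^\ep(1+\sqrt H)^2\cdot\frac{1+H}H\cdot\frac{1+H}{H^2}\cdot Z^{-\frac12}C(C+q)\\
&\ll x^\ep(1+H^{-1})^3Z^{-\frac12}C(C+q).
\end{align*}
This proves \eqref{Fstar}.

The bounds \eqref{F0} and \eqref{Fstar} also hold for $l+h$. By \eqref{heights}, the range in \eqref{Fstar} covers the major arcs and their translates by $ty$. So by the Cauchy--Schwarz inequality, the three products in \eqref{circle} that involve $F_l^*$ or $F_{l+h}^*$ contribute
\[
O\big(x^\ep B^6Z^{-\frac14}C(C+q)\big)
\]
on the major arcs. We add this to \eqref{minor} and \eqref{main} and multiply by $e^{2\pi h/x}\ll1$. This proves Proposition~\ref{propMain}.\qed

\end{document}
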